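\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\thesubsection.\arabic*)}

\newcommand{\defnword}[1]{\textbf{#1}}
\newcommand{\on}[1]{\operatorname{#1}}

\numberwithin{equation}{subsection}
\newtheorem{introthm}{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\Sig}{\mathfrak{S}}
\newcommand{\cE}{\mathcal{E}}
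\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Lie}{\on{Lie}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Gal}{\on{Gal}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Fil}{\on{Fil}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Sh}{\on{Sh}}
\newcommand{\GL}{\on{GL}}
\newcommand{\GSp}{\on{GSp}}
\newcommand{\SO}{\on{SO}}
\newcommand{\pow}[1]{[\![#1]\!]}

\begin{document}
\title{Integral canonical models via secant directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof, the same for every prime, that Shimura varieties of abelian type have integral canonical models at hyperspecial level. Smoothness is deduced from a first order computation of secant directions, so that no deformation space with $G$-structure has to be constructed.
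\end{abstract}

\maketitle

\section*{Introduction}

This note gives a new proof of the following theorem. It is due to Kisin~\cite{Kis10} for $p>2$, and to Kim and Madapusi Pera~\cite{KMP} in general; see also the work of Vasiu~\cite{Vas99}.

\begin{introthm}\label{thm:main}
Let $(G,X)$ be a Shimura datum of abelian type with reflex field $E$. Let $p$ be any prime, $K_p\subset G(\Q_p)$ a hyperspecial subgroup, and $v\vert p$ a place of $E$. Then the varieties $\Sh_{K_pK^p}(G,X)$, for $K^p\subset G(\A_f^p)$ neat, have integral canonical models over $\co_{E,(v)}$.

That is, they have smooth quasi-projective models, which form a tower with finite \'etale transition maps and an action of $G(\A_f^p)$. The limit $\cS_{K_p}$ of the tower is regular and formally smooth, and $\cS_{K_p}(S)=\cS_{K_p}(S_E)$ for every regular, formally smooth $\co_{E,(v)}$-scheme $S$.
\end{introthm}

The main difficulty is in the Hodge type case. There one takes the closure of the Shimura variety in a moduli scheme of abelian varieties, and has to show that each of its formal branches $R$ is a power series ring. The known proofs first construct a smooth candidate and then identify $R$ with it. In~\cite{Kis10} and~\cite{KMP} the candidate is a deformation ring of Faltings, and one has to characterize its points over ramified rings of integers. For $p=2$ this uses Lau's classification of $p$-divisible groups and its compatibility with Kisin's functor on crystalline representations. The identification also uses the theorems of Deligne and Blasius--Wintenberger on Hodge cycles. Recently, Madapusi and Youcis~\cite{MY26} have streamlined the argument by means of the smooth stacks of prismatic $F$-gauges constructed by Gardner and Madapusi~\cite{GM24}.

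Here we construct no candidate. Two distinct points of $R$ with values in a ring of integers agree modulo some power $\pi^n$ of the uniformizer, and their difference modulo $\pi^{n+1}$ is a tangent vector to the deformation space of the abelian variety. We call it their \emph{secant direction}. A computation over the dual numbers shows that all secant directions lie in one subspace of dimension $d=\dim X$. A general linear projection onto $d$ coordinates is therefore finite and injective on points, and so it is an isomorphism.

The $p$-adic Hodge theory that we take as known consists of the basic properties of the prismatic $H^1$ of an abelian scheme (Theorem~\ref{thm:prismatic}) and Fontaine's theory of \'etale $\varphi$-modules. The proof of smoothness uses no classification of $p$-divisible groups or of crystalline representations, and no deformation theory beyond the first order. The theorems on Hodge cycles are replaced by a maximum principle (Proposition~\ref{prop:constant}) and a trace computation (Lemma~\ref{lem:dimension}). As in the earlier proofs, we use Deligne's theory of Shimura varieties in characteristic $0$, and the extension property rests on a purity theorem for abelian schemes~\cite{VZ10}. We do not revisit the application to K3 surfaces in~\cite{KMP}.

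Several ideas are borrowed. The global plan is that of~\cite{Kis10}. Proposition~\ref{prop:key} is a form of Kisin's key lemma, and Proposition~\ref{prop:free} is a variant of his twisting argument; both are proved here. The closest antecedent of our bound on secants is the point count in~\cite[\S 2]{KMP}, which also works over the rings $W\pow{u}/u^n$ and uses Dwork's trick. Specializing tensors through a perfectoid cover is in the spirit of~\cite{PR24}. Lemma~\ref{lem:projection} is a mixed characteristic analogue of a familiar property of Whitney's cone of limits of secants~\cite{Whi65}.

On notation: reductive groups have connected fibers, a subscript often denotes base change, and a scheme is regular if its local rings are regular noetherian rings.

\section{Prismatic cohomology and $G$-structures}\label{sec:prismatic}

Put $k=\overline{\F}_p$, $W=W(k)$ and $K_0=W[1/p]$, and let $\sigma$ be the Frobenius of $W$. Let $K_0^\alg$ be an algebraic closure of $K_0$, with completion $C$. The letter $L$ denotes a finite extension of $K_0$ in $K_0^\alg$. In this section and the next, $\Lambda$ is a free $\Z_p$-module of rank $2g$, and $G\subset\GL(\Lambda)$ is a closed reductive subgroup over $\Z_p$, with Lie algebra $\fg$.

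\subsection{}\label{subsec:prisms}
We will use three kinds of bounded prisms $(B,(\xi))$ in the sense of~\cite{BS22}. In each case $B$ is a local $W$-algebra with residue field $k$ and Frobenius lift $\varphi$.
\begin{itemize}
\item $B=\Sig=W\pow{u}$ with $\varphi(u)=u^p$, and $\xi=\cE(u)$ is the Eisenstein polynomial of a uniformizer $\pi\in L$, scaled so that $\cE(0)=p$. Here $B/\xi=\co_L$.
\item $B$ is finite free over $W$ with reduced quotient $W$, and $\xi-p$ is nilpotent. Here $B[1/\xi]=B[1/p]$. Examples are $(W,p)$ and $(\Sig_n,\cE)$, where $\Sig_n=\Sig/u^n$.
\item $B=W(S^\flat)$ and $B/\xi=S$, where $S$ is a $p$-torsion free local perfectoid $W$-algebra containing a compatible system $p^\flat$ of $p$-power roots of $p$. Here $S^\flat/p^\flat=S/p$.
\end{itemize}
For an abelian scheme $A$ of dimension $g$ over $B/\xi$, let $M(A/B)$ be the first prismatic cohomology group, relative to $B$, of its $p$-adic completion.

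\begin{theorem}[Bhatt--Scholze]\label{thm:prismatic}
\mbox{}
\begin{enumerate}
\item\label{pr:free} The $B$-module $M=M(A/B)$ is free of rank $2g$. It carries maps $F:\varphi^*M\to M$ and $V:M\to\varphi^*M$ with $FV=\xi$ and $VF=\xi$. The pair $(M,F)$ is functorial in $A$ and commutes with base change along maps of prisms.
\item\label{pr:cris} If $\xi=p$, there is a functorial, Frobenius equivariant isomorphism $\varphi^*M\simeq H^1_\cris(A/B)$.
\item\label{pr:etale} If $B=W(S^\flat)$, an identification of the dual Tate module of $A_{S[1/p]}$ with the constant sheaf $\Lambda$ gives a Frobenius equivariant isomorphism
\[
c:\Lambda\otimes_{\Z_p}W(S^\flat[1/p^\flat])\xrightarrow{\simeq}M\otimes_BW(S^\flat[1/p^\flat]),
\]
functorial in all the data.
\end{enumerate}
\end{theorem}
\begin{proof}
All the prismatic cohomology groups of an abelian scheme are finite projective, with $H^1$ of rank $2g$~\cite[\S 4.5]{ALB23}. Given this, the first two assertions are parts (1), (5) and (6) of~\cite[Theorem 1.8]{BS22}.

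The torsors $p^n:A\to A$ map $\Lambda/p^n$ to the \'etale $H^1$ of the adic generic fiber of $A$ with coefficients in $\Z/p^n$. Part (4) of the same theorem maps this group to the Frobenius invariants of $M\otimes W_n(S^\flat[1/p^\flat])$. This defines $c$. If $S$ is the ring of integers of an algebraically closed non-archimedean field, both maps are bijective. Then $c$ is an isomorphism, because \'etale $\varphi$-modules over an algebraically closed field are trivial. In general, it follows that $\det c$ modulo $p$ vanishes at no point of the Berkovich spectrum of $S^\flat[1/p^\flat]$, so it is a unit.
\end{proof}

\subsection{}\label{subsec:G-structure}
Since $G$ is reductive, the quotient $Q=\GL(\Lambda)/G$ is affine and of finite type over $\Z_p$; see~\cite[\S 6]{CTS79} or~\cite[\S 9]{Alp14}. Choosing a finitely generated subrepresentation of its coordinate ring that contains a set of generators, we get an equivariant closed immersion $Q\subset\A^r$, where $\GL(\Lambda)$ acts linearly on $\A^r$.

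By a basis of $M=M(A/B)$ we mean an isomorphism $\Lambda_B\simeq M$. It turns $F$ into an element of $\GL(\Lambda)(B[1/\xi])$. A \defnword{$G$-structure} on $M$ is a point $s\in Q(B)\subset B^r$ such that
\begin{equation}\label{eq:invariant}
s=F\cdot\varphi(s)\quad\text{in }B[1/\xi]^r.
\end{equation}
A change of basis $a$ replaces $(F,s)$ by $(a^{-1}F\varphi(a),a^{-1}s)$, so the notion is intrinsic. It is compatible with base change. A \defnword{$G$-basis} is a basis in which $s$ is the identity coset; in such a basis $F\in G(B[1/\xi])$. Since $G$ is smooth, $G$-bases exist over prisms of the first two kinds, and they lift along surjections of such prisms.

In the situation of~\ref{pr:etale}, the matrix of $c$ satisfies $c=F\varphi(c)$. Hence the coset
\[
s_\et=cG\in Q\bigl(W(S^\flat[1/p^\flat])\bigr)
\]
satisfies the equation in~\eqref{eq:invariant}. It is unchanged if the identification with $\Lambda$ is altered by an element of $G(\Z_p)$. We will show that $s_\et$ has no denominators. Let $\mathfrak{A}$ be the $p$-adic completion of $\Sig[1/u]$. The next lemma is~\cite[Proposition 2.1.12]{Kis06}; compare also~\cite[Theorem 7.2]{BS23} and its proof.

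\begin{lemma}\label{lem:no poles}
If $F\in\GL_r(\Sig[1/\cE])$ and $s\in\mathfrak{A}^r$ satisfy $s=F\varphi(s)$, then $s\in\Sig^r$.
\end{lemma}
\begin{proof}
Let $e=\deg\cE$, and choose $h\geq 0$ such that $\cE^hF^{-1}$ has entries in $\Sig$. Let $N_0\subset\mathfrak{A}$ be the $\Sig$-span of $1$ and the coordinates of $s$. It is stable under $\cE^h\varphi$, and so are the finitely generated $\Sig$-modules $N_i=\mathfrak{A}\cap p^{-i}N_0$. The image of $N_i$ in $k(\!(u)\!)$ is therefore $u^{-j}k\pow{u}$ with $eh-pj\geq -j$. This bounds $j$ independently of $i$. So $N=\bigcup_iN_i$ contains an element $f$ whose image generates that of $N$. As $N\cap p\mathfrak{A}=pN$, successive approximation gives $N=\Sig f$.

Since $1\in N$, the coordinates of $s$ lie in the fraction field of the factorial ring $\Sig$, and their least common denominator $b$ is prime to $p$. Since $\varphi$ is flat, $\varphi(b)$ is the least common denominator of $\varphi(s)$. The equation for $s$ now shows that $\varphi(b)$ is a unit multiple of $\cE^mb$ for some $m\in\Z$. Comparing the $p$-adic valuations of the lowest non-zero coefficients gives $m=0$. Comparing $u$-adic orders modulo $p$ then shows that $b$ is a unit.
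\end{proof}

A system $\pi^\flat$ of $p$-power roots of $\pi$ defines a map of prisms $\Sig\to W(\co_C^\flat)$, with $u\mapsto[\pi^\flat]$. It extends to an embedding $\mathfrak{A}\subset W(C^\flat)$.

\begin{proposition}\label{prop:key}
Let $A$ be an abelian scheme over $\co_L$, with an identification $T_p(A_C)^\vee=\Lambda$ under which $\Gal(K_0^\alg/L)$ acts through $G(\Z_p)$. Then $s_\et$ comes from a unique $G$-structure on $M(A/\Sig)$.
\end{proposition}
\begin{proof}
Work in a basis of $M(A/\Sig)$. Let $\Gamma_\infty\subset\Gal(K_0^\alg/L)$ be the stabilizer of $\pi^\flat$. By functoriality, $\tau(c)\in c\,G(\Z_p)$ for $\tau\in\Gamma_\infty$, so $s_\et$ is fixed by $\Gamma_\infty$. Fontaine's equivalence between \'etale $\varphi$-modules $N$ over $\mathfrak{A}$ and representations of $\Gamma_\infty$ (see~\cite[A.1.2]{Fon90} and~\cite[\S 2.1]{Kis06}) gives
\[
N^{\varphi=1}=\bigl(N\otimes_{\mathfrak{A}}W(C^\flat)\bigr)^{\varphi=1,\,\Gamma_\infty}.
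\]
Thus $s_\et\in\mathfrak{A}^r$, and Lemma~\ref{lem:no poles} gives $s_\et\in\Sig^r$. Since $Q$ is closed in $\A^r$, we have $s_\et\in Q(\Sig)$.
\end{proof}

\subsection{}\label{subsec:family}
Let $R$ be a complete noetherian local domain, flat over $W$, with residue field $k$. Let $A$ be an abelian scheme over $R$ with special fiber $A_0$, and put $M_0=M(A_0/W)$. Suppose that the dual Tate module of $A_{R[1/p]}$ is the twist of $\Lambda$ by a given pro-\'etale $G(\Z_p)$-torsor.

A \defnword{point} of $R$ is a local map of $W$-algebras $x:R\to\co_L$, for some $L$. Given a point and a choice of $\pi^\flat$, Proposition~\ref{prop:key} provides a $G$-structure $s_x$ on $M(A_x/\Sig)$.

\begin{proposition}\label{prop:constant}
The $G$-structure $s_0=s_x\bmod u$ on $M_0$ is independent of $x$, $L$ and $\pi^\flat$.
\end{proposition}
\begin{proof}
Let $R^+$ be the integral closure of $R$ in an algebraic closure of its fraction field. It is local with residue field $k$, and its $p$-adic completion $S$ is perfectoid~\cite[Example 3.8]{BIM19}. Let $\tilde{x}$ run over all extensions of points of $R$ to maps $R^+\to\co_C$. We claim that
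\begin{equation}\label{eq:maximum}
R^+/p\to\prod_{\tilde{x}}\co_C/p
\end{equation}
is injective. Equivalently, if all values $\tilde{x}(f)$ of some $f\in R^+[1/p]$ are integral, then $f\in R^+$. Indeed, $R$ is finite over a power series ring $P$ over $W$, and the minimal polynomial of $f$ over $\on{Frac}P$ has coefficients in $P[1/p]$. By lying over, every root of its specialization at a point of $P$ is a value $\tilde{x}(f)$. So its coefficients are bounded by $1$ on the open unit polydisc. They therefore lie in $P$, which proves the claim.

The $G(\Z_p)$-torsor is trivial over $R^+[1/p]$. After choosing a basis of $M(A_S/W(S^\flat))$, we thus have a point $s_\et\in W(S^\flat[1/p^\flat])^r$. Its image under $\tilde{x}$ is the base change of $s_x$, so it lies in $W(\co_C^\flat)^r$. Hence each Witt component $a\in S^\flat[1/p^\flat]$ of a coordinate of $s_\et$ is integral at every $\tilde{x}$. If $(p^\flat)^na\in S^\flat$ with $n\geq 1$, then the image of this element in $S^\flat/p^\flat=R^+/p$ is killed by~\eqref{eq:maximum}, so $(p^\flat)^{n-1}a\in S^\flat$. It follows that $a\in S^\flat$.

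So $s_\et$ is defined over $W(S^\flat)$. For every $\tilde{x}$, the composite $W(S^\flat)\to W(\co_C^\flat)\to W$ is induced by the residue map of $S$, and it carries $s_\et$ to $s_x\bmod u$.
\end{proof}

\subsection{}\label{subsec:delta}
Identify $M_0$ with $\Lambda_W$ by a $G$-basis for $s_0$. Write $F_0\in G(K_0)$ for its Frobenius, and $V_0=pF_0^{-1}$. By the Cartan decomposition, $F_0\in\mu(p)G(W)$ for some cocharacter $\mu$ of $G_W$. Since $F_0$ and $V_0$ are integral, the weight decompositions for $\mu$ have the form
\[
\Lambda_W=\Lambda^0\oplus\Lambda^1,\qquad \fg_W=\fg^{-1}\oplus\fg^0\oplus\fg^1.
\]
We set $\delta=\on{rank}\fg^{-1}=\on{rank}\fg^1$. This is the multiplicity of $p^{-1}$ as an elementary divisor of $\on{Ad}(F_0)$, so it depends only on $(M_0,s_0)$.

\section{Deformation theory}\label{sec:deformation}

Keep the notation of~\eqref{subsec:family} and~\eqref{subsec:delta}. Let $D=W\pow{t_1,\ldots,t_{g^2}}$ be the universal deformation ring of $A_0$, so that $A$ defines a map $D\to R$. This section proves the following criterion.

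\begin{proposition}\label{prop:smooth}
If $D\to R$ is surjective and $\dim R=\delta+1$, then $R$ is a power series ring over $W$.
\end{proposition}

\subsection{}\label{subsec:kappa}
Put $T=k^{g^2}$. For $w\in T$, let $A_w$ be the deformation over the dual numbers $k[\epsilon]$ given by $t_i\mapsto w_i\epsilon$. Consider the prism $(W[\epsilon],p)$ with $\varphi(\epsilon)=0$. In a basis of $M(A_w/W[\epsilon])$ lifting that of $M_0$, write $F=F_0+\epsilon F_1$ and $V=V_0+\epsilon V_1$. Set
\[
\kappa(w)=F_1V_0\bmod p\ \in\End(\Lambda_k).
\]
A change of basis $1+\epsilon a$ replaces $F_1$ by $F_1-aF_0$, and hence $F_1V_0$ by $F_1V_0-pa$. So $\kappa(w)$ is well defined, and it vanishes only if $F=F_0$ in some basis. The next lemma says that $\kappa$ behaves like the Kodaira--Spencer map.

\begin{lemma}\label{lem:KS}
The map $\kappa$ is a $k$-linear injection of $T$ into $\Hom(\Lambda^1,\Lambda^0)_k$.
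\end{lemma}
\begin{proof}
The image of $F_0$ modulo $p$ is $\Lambda^0_k$. It is killed by $\kappa(w)$, since $V_0F_0=p$. It contains the image of $\kappa(w)$, since $FV=p$ gives $F_1V_0=-F_0V_1$. For linearity, use the universal first order deformation and the prism $D/(t_1,\ldots,t_{g^2})^2$, with $\xi=p$ and $\varphi(t_i)=0$. If the Frobenius there is $F_0+\sum t_iN_i$, then base change gives $\kappa(w)=\sum w_iN_iV_0$.

Suppose that $\kappa(w)=0$. Let $B=W[z]/z^{2p}$, with $\xi=p$ and $\varphi(z)=z^p$. Let $A'$ be the deformation over $B/p$ given by $t_i\mapsto w_iz$. Then $M(A'/B)$ has a basis in which $F\equiv F_0$ modulo $z^2$. By~\ref{pr:cris}, $H^1_\cris(A'/B)$ has a basis $(e_j)$ in which Frobenius is the constant matrix $\varphi(F)=\sigma(F_0)$. Modulo $p$, the kernel of the linearized Frobenius is the Frobenius pullback of the Hodge filtration $\Fil^1\subset H^1_\dR(A')$. So the coordinates of $\Fil^1$ in a standard chart of the Grassmannian have constant $p$-th powers in $k[z]/z^{2p}$. They are therefore constant modulo $z^2$.

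Now reduce modulo $z^2$, writing $\epsilon$ for $z$. The trivial divided powers on $(\epsilon)$ give a Frobenius equivariant identification
\[
H^1_\cris(A_w/W[\epsilon])=H^1_\cris(A_0/W)\otimes_WW[\epsilon].
\]
Since $\varphi(\epsilon)=0$, the semilinear Frobenius takes values in $H^1_\cris(A_0/W)$. Each $pe_j$ is a $W$-linear combination of such values, so $e_j\in H^1_\cris(A_0/W)$. The Hodge filtration of $A_w$ is thus the constant lift of that of $A_0$. First order deformations of $A_0$ are classified by lifts of the Hodge filtration~\cite[Chapter V]{Mes72}, so $w=0$.
\end{proof}

\begin{defn}\label{defn:secant}
Suppose that $D\to R$ is surjective, and let $x,y:R\to\co_L$ be distinct points. Let $n\geq1$ be the largest integer such that $x\equiv y$ modulo $\pi^n$. The \defnword{secant direction} of $x$ and $y$ is the non-zero vector $w\in T$ defined by
\[
y(t_i)\equiv x(t_i)+w_i\pi^n\pmod{\pi^{n+1}}.
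\]
\end{defn}

\begin{lemma}\label{lem:secant}
Every secant direction $w$ satisfies $\kappa(w)\in\fg^{-1}_k$.
\end{lemma}
\begin{proof}
With $x,y,n$ as above, form the prism
\[
B=\Sig_{n+1}\times_{\Sig_n}\Sig_{n+1}=\Sig_{n+1}\oplus W\epsilon,\qquad\xi=\cE,
\]
where $\Sig_{n+1}$ is embedded diagonally and $\epsilon=(0,u^n)$. We have $u\epsilon=\epsilon^2=0$, and $\varphi(\epsilon)=0$ because $pn\geq n+1$. So $B/uB$ is the prism $W[\epsilon]$ of~\eqref{subsec:kappa}. Let $A'$ be the deformation of $A_0$ over
\[
B/\cE=(\co_L/\pi^{n+1})\oplus k\epsilon
\]
given by $t_i\mapsto x(t_i)+w_i\epsilon$. Under the two projections it becomes $A_x$ and $A_y$ modulo $\pi^{n+1}$, and modulo $u$ it becomes $A_w$.

Choose a basis of $M(A'/B)$. Its Frobenius is a pair $(F_x,F_y)$ of matrices over $\Sig_{n+1}$ that agree modulo $u^n$, and $s_x,s_y$ give points of $Q(\Sig_{n+1})$. These points agree modulo $u$, by Proposition~\ref{prop:constant}. Suppose that they agree modulo $u^m$, where $1\leq m<n$. Then $\varphi(s_x)\equiv\varphi(s_y)$ modulo $u^{m+1}$, so
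\[
s_x=F_x\varphi(s_x)=F_y\varphi(s_y)=s_y\quad\text{in }\Sig_{m+1}[1/p]^r.
\]
As $\Sig_{m+1}$ has no $p$-torsion, they agree modulo $u^{m+1}$. By induction they agree modulo $u^n$. The pair $(s_x,s_y)$ is therefore a $G$-structure on $M(A'/B)$.

Its reduction modulo $u$ is a $G$-structure on $M(A_w/W[\epsilon])$ lifting $s_0$. In a $G$-basis lifting that of $M_0$, we get
\[
1+\epsilon p^{-1}F_1V_0=(F_0+\epsilon F_1)F_0^{-1}\in G(K_0[\epsilon]).
\]
Hence $F_1V_0$ lies in $\fg_{K_0}\cap\End(\Lambda_W)=\fg_W$, and $\kappa(w)\in\fg_k$. By Lemma~\ref{lem:KS}, $\kappa(w)$ has weight $-1$.
\end{proof}

\begin{lemma}\label{lem:projection}
Let $R$ be a $W$-flat quotient domain of $D$, of dimension $d+1$. If all its secant directions lie in a subspace $T'\subset T$ of dimension at most $d$, then $R$ is a power series ring over $W$.
\end{lemma}
\begin{proof}
Since $k$ is infinite, we can choose $d$ linear forms in the $t_i$ that are a system of parameters for $R/p$ and have no common zero on $T'\smallsetminus\{0\}$. Lift them to linear forms $\lambda_1,\ldots,\lambda_d$ over $W$. The map $P=W\pow{\lambda_1,\ldots,\lambda_d}\to R$ is finite, and it is injective for reasons of dimension.

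It is generically \'etale, as the fraction fields have characteristic $0$. If its degree were greater than $1$, some point of $P$ would extend to two distinct points of $R$. Their secant direction would be a non-zero vector of $T'$ killed by every $\lambda_j$, which is impossible. So the degree is $1$, and $R=P$ because $P$ is normal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
By Lemmas~\ref{lem:KS} and~\ref{lem:secant}, we can apply Lemma~\ref{lem:projection} with $d=\delta$ and $T'=\kappa^{-1}(\fg_k^{-1})$.
\end{proof}

\section{Integral canonical models}\label{sec:hodge}

\subsection{}
From now on $(G,X)$ is a Shimura datum, $G_{(p)}$ is a reductive model of $G$ over $\Z_{(p)}$, and $K=K_pK^p$ with $K_p=G_{(p)}(\Z_p)$. Put $\Sh_{K_p}=\varprojlim_{K^p}\Sh_K$. We always take $K^p$ to be neat~\cite[0.6]{Pin90}. This means that, for $(g_\ell)\in K^p$, no root of unity other than $1$ lies in the group generated by the eigenvalues of $g_\ell$ for every $\ell\neq p$. The eigenvalues are taken in any faithful representation, and the image of $K^p$ in $G^\ad(\A_f^p)$ has the same property.

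Let $\Q^p\subset\Qbar\subset\CC$ be the largest extension of $\Q$ unramified at $p$. It contains $E$, since $G_{\Q_p}$ splits over an unramified extension. For $E'\subset\Q^p$, let $\co_{E',(p)}$ be the integral closure of $\Z_{(p)}$ in $E'$.

It is convenient to state the extension property at finite level. A \defnword{test ring} is a strictly henselian regular local ring $(O,\mathfrak{m})$ with $p\in\mathfrak{m}\smallsetminus\mathfrak{m}^2$.

\begin{defn}\label{defn:good}
Let $Y$ be a smooth variety over $E'\subset\Q^p$, and $\widetilde{Y}\to Y$ a pro-finite \'etale cover. A \defnword{good model} for $\widetilde{Y}\to Y$ is a smooth quasi-projective model $\cY$ of $Y$ over $\co_{E',(p)}$ such that:
\begin{enumerate}
\item\label{good:cover} $\widetilde{Y}$ extends to a pro-finite \'etale cover $\widetilde{\cY}\to\cY$;
\item\label{good:extend} for every test ring $O$, each point of $Y(O[1/p])$ that lifts to $\widetilde{Y}$ lies in $\cY(O)$.
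\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:formal}
\mbox{}
\begin{enumerate}
\item\label{formal:extension} Let $\cY$ be a good model and $S$ a regular, formally smooth $\Z_{(p)}$-scheme. Every map $S[1/p]\to\widetilde{Y}$ extends uniquely to a map $S\to\widetilde{\cY}$.
\item\label{formal:functorial} Let $\cY'$ and $\cY$ be good models. Every map of schemes $Y'\to Y$ that lifts to the covers extends uniquely to $\cY'\to\cY$. In particular, good models are unique.
\item\label{formal:descent} If $\widetilde{Y}\to Y$ has a good model after base change to $\Q^p$, then it has a good model.
\end{enumerate}
\end{lemma}
\begin{proof}
The strict local rings of $S$ at points of characteristic $p$ are test rings. A map $S[1/p]\to\cY$ extends to $S$ as soon as it extends over each of them. Indeed, the extensions descend to the local rings by faithful flatness, spread out by finite presentation, and glue by separatedness. With~\ref{good:extend} this gives a map $S\to\cY$ in the first assertion, and it lifts to $\widetilde{\cY}$ because $S$ is normal. For the second, take $S=\cY'$ and note that its strict local rings lift to $\widetilde{\cY}'$.

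For the third, $\Gal(\Q^p/E')$ acts on the good model by~\ref{formal:functorial}. This model is quasi-projective and is defined over a finite \'etale Galois extension of $\co_{E',(p)}$, so it descends. Both conditions of Definition~\ref{defn:good} can be checked after the base change.
\end{proof}

\subsection{}\label{subsec:hodge}
For the rest of this section, $(G,X)$ is of Hodge type, with symplectic representation $G\subset\GSp(H)$. Choose a $\Z_{(p)}$-lattice $H_{(p)}\subset H$ on which $G_{(p)}$ acts.

The map $G_{(p)}\to\GL(H_{(p)})$ is a closed immersion. By~\cite[Corollary 1.3]{PY06}, this holds provided that $G_{\Qbar}$ has no normal subgroup isomorphic to $\SO_{2n+1}$ with $n\geq1$. The proviso is automatic, as Madapusi Pera observed (see~\cite[\S 3]{KMP}). Such a subgroup would be a direct factor, and after a Galois conjugation the Hodge cocharacter would project non-trivially to it. The weights of this projection on a non-trivial irreducible representation of $\SO_{2n+1}$ are integers, symmetric about $0$ and not all zero. So two Hodge weights on $H_\CC$ would differ by at least $2$, which is false.

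For all sufficiently small $K^p$, the variety $\Sh_K$ is a closed subscheme of $\mathcal{A}_E$, where $\mathcal{A}$ is a quasi-projective moduli scheme over $\Z_{(p)}$ of polarized abelian schemes with prime-to-$p$ level structure~\cite[2.1.2 and \S 2.3]{Kis10}. The degree of the polarization may be divisible by $p$. Let $\cS^-$ be the closure of $\Sh_K$ in $\mathcal{A}\otimes\co_{E,(p)}$, let $\cS_K$ be its normalization, and let $A$ be the universal abelian scheme. Over $\Sh_K$, the dual $p$-adic Tate module of $A$ is the twist of $\Lambda=H_{(p)}^\vee\otimes\Z_p$ by the $K_p$-torsor obtained by shrinking the level at $p$.

Fix a map $\co_{E,(p)}\to W$. For $x\in\cS^-(\co_L)$, we can apply~\eqref{subsec:delta} with $R=\co_L$ to get an integer $\delta(x)$. By Proposition~\ref{prop:constant}, it does not change when $L$ is enlarged.

\begin{lemma}\label{lem:dimension}
If $G^\ad$ is simple over $\Q$, then $\delta(x)=\dim X$.
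\end{lemma}
\begin{proof}
Choose an $E$-isomorphism $K_0^\alg\simeq\CC$. The Hodge decomposition of $H^1(A_x(\CC),\CC)=H^\vee_\CC$ is given by a cocharacter $\nu$ of $G_\CC$ with weight $1$ on $H^{1,0}$ and weight $0$ on $H^{0,1}$. Its weight spaces of weights $\pm1$ in $\Lie G_\CC$ have dimension $\dim X$. We compare $\nu$ with the cocharacter $\mu$ of~\eqref{subsec:delta}. Write $\dot{\mu},\dot{\nu}\in\Lie G_\CC$ for their derivatives, which are idempotents in $\End(H^\vee_\CC)$.

The elements of $\cB=\End_G(H_{(p)}^\vee)$ respect the Hodge structure. After enlarging $L$, they are therefore induced by elements of $\End(A_x)\otimes\Z_{(p)}$. The resulting action of $\cB$ on $M_0=\Lambda_W$ is the obvious one, because $c$ is functorial and $\cB$ commutes with $G$. Consider the $\cB\otimes\co_L$-module $\omega=H^0(A_x,\Omega^1)$. By Dieudonn\'e theory, $\sigma^*\omega_k$ is the cokernel of Frobenius on $H^1_\cris(A_0/W)$. So~\ref{pr:cris} gives a $\cB$-equivariant isomorphism $\omega_k\simeq\on{coker}F_0=\Lambda^1_k$. On the other hand, $\omega_\CC=H^{1,0}$.

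Let $e_\chi\in\cB\otimes W$ be the projectors onto the weight spaces in $\Lambda_W$ of the maximal central torus of $G_{(p),W}$. Computing the rank of $e_\chi\omega$ in the two fibers, we find that
\[
\Tr(e_\chi\dot{\mu})=\Tr(e_\chi\dot{\nu})\quad\text{for all }\chi.
\]
On each weight space the center of $\Lie G_\CC$ acts by scalars, and $\Lie G^\der_\CC$ acts with trace zero. Hence $\dot{\mu}=z+m$ and $\dot{\nu}=z+m'$ with the same central element $z$, and with $m,m'\in\Lie G^\der_\CC$. Moreover $\Tr(zm)=\Tr(zm')=0$. Since
\[
\Tr(\dot{\mu}^2)=\Tr(\dot{\mu})=\Tr(\dot{\nu})=\Tr(\dot{\nu}^2),
\]
we obtain $\Tr(m^2)=\Tr(m'^2)$.

On each simple factor of $\Lie G^\der_{\Qbar}$, the trace form of $H$ is a multiple of the Killing form. The multiple is a positive rational number, as one sees by evaluating on a coroot. Both forms are defined over $\Q$, and the factors are Galois conjugate, so the multiple is the same for all factors. The Killing form thus has the same value on $(m,m)$ and $(m',m')$. These values are $2\delta(x)$ and $2\dim X$.
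\end{proof}

\begin{proposition}\label{prop:hodge}
If $G^\ad$ is simple over $\Q$, then $\cS_K$ is a good model for $\Sh_{K_p}\to\Sh_K$.
\end{proposition}
\begin{proof}
Take any map $\co_{E,(p)}\to W$. Let $R$ be the quotient by a minimal prime of the complete local ring of $\cS^-_W$ at a $k$-point. It is flat over $W$ of dimension $\dim X+1$, and it is a quotient of the deformation ring $D$. By Lemma~\ref{lem:dimension} and Proposition~\ref{prop:smooth}, it is a power series ring over $W$. By excellence, the complete local rings of $\cS_{K,W}$ at its $k$-points are the normalizations of these rings $R$. So $\cS_K$ is smooth.

The torsor $\Sh_{K_p}\to\Sh_K$ embeds in the torsor of bases of the prime-to-$p$ Tate module of $A$. The latter extends over $\cS_K$, which gives~\ref{good:cover}.

Let $O$ be a test ring, and let $y\in\Sh_K(O[1/p])$ lift to $\Sh_{K_p}$. For $\ell\neq p$, the $\ell$-adic Tate module of $A_y$ is constant. By the N\'eron--Ogg--Shafarevich criterion, $A_y$ extends over an open subset of $\Spec O$ containing $\Spec O[1/p]$ and the prime $pO$. By~\cite[Corollaries 4 and 5]{VZ10}, which apply for every $p$ because $O/p$ is regular, an abelian scheme over such an open subset extends over $O$. The polarization and level structure extend since $O$ is normal~\cite[Chapter I]{FC90}. We get an $O$-point of $\mathcal{A}\otimes\co_{E,(p)}$. It lies in $\cS^-$ by flatness, and lifts to $\cS_K$ by normality.
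\end{proof}

\section{Shimura varieties of abelian type}\label{sec:abelian}

In this section $(G,X)$ is of abelian type. We realize the components of its model as free quotients of those just constructed.

\subsection{}\label{subsec:components}
Fix a component $X^+\subset X$, with stabilizer $G(\Q)_+$. For any Shimura datum with hyperspecial level at $p$, the geometric components of $\Sh_K$ are defined over $\Q^p$, and $G(\A_f^p)$ permutes those of $\Sh_{K_p}$ transitively. These facts follow from the reciprocity law and weak approximation; see~\cite[\S 2.6]{Del79} and~\cite[\S 2.2]{Kis10}.

Let $Y\subset\Sh_{K,\Q^p}$ and $\widetilde{Y}\subset\Sh_{K_p,\Q^p}$ be the components containing the image of $X^+\times\{1\}$. Then $Y(\CC)=\Gamma\backslash X^+$, where $\Gamma$ is the image of $G(\Q)_+\cap K$ in $G^\ad(\Q)$. This group lies in the neat compact group
\[
K^{p,\ad}=\on{im}\bigl(K^p\to G^\ad(\A_f^p)\bigr).
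\]
Every component of $\Sh_{K,\Q^p}$ is a Hecke translate of the variety $Y$ attached to a conjugate of $K^p$, and $K^p$ permutes the components above it transitively. By~\ref{formal:descent}, the covers $\Sh_{K_p}\to\Sh_K$ will therefore have good models for all neat $K^p$, once the covers $\widetilde{Y}\to Y$ do.

\subsection{}\label{subsec:cover}
We use Deligne's construction~\cite[2.3.7--2.3.10]{Del79}, in the unramified form given by~\cite[Lemma 3.4.13]{Kis10} and its proof. It attaches to each $\Q$-simple factor of $(G^\ad,X^\ad)$ a datum of Hodge type, unramified at $p$, with that factor as its adjoint datum. If $(G_1,X_1)$ is the product of these data, then $G_1^\der\to G^\ad$ factors through $G^\der$. By real approximation we may assume that $X^+$ is also a component of $X_1$. Let $G_{1,(p)}$ be the reductive model of $G_1$ with adjoint group $G_{(p)}^\ad$, and put $K_{1,p}=G_{1,(p)}(\Z_p)$.

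Let $K_1^p$ be a product of sufficiently small levels, and define $\widetilde{Y}_1\to Y_1$ as above. Applying Proposition~\ref{prop:hodge} to each factor, we obtain a good model $\cY_1$ for this cover. Let $H$ be the sum of the symplectic representations of the factors, and $A\to\cY_1$ the product of their abelian schemes.

The group $\Gamma_1=G_1(\Q)_+\cap K_1$ is neat. Its image in $G_1/G_1^\der$ is finite, because this torus is isogenous to the product of a split torus and an $\R$-anisotropic one. So $\Gamma_1$ lies in $G_1^\der(\Q)$ and injects into $G^\ad(\Q)$. The cover $\widetilde{\cY}_1\to\cY_1$ is a torsor under the closure $\widehat{\Gamma}_1$ of $\Gamma_1$ in $G_1^\der(\A_f^p)$.

\subsection{}\label{subsec:action}
For small $K_1^p$, the map $G_1^\der\to G$ carries $\Gamma_1$ into $K$. The identity of $X^+$ then induces a finite \'etale cover $Y_1\to Y$ over $\CC$, and in the limit a map $\widetilde{Y}_1\to\widetilde{Y}$.

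These maps are defined over $\Q^p$. To see this, use the standard auxiliary group $G_2=(G_1\times_{G^\ad}G)^\circ$. It is unramified at $p$, and it carries a Shimura datum with component $X^+$ that maps to both $(G_1,X_1)$ and $(G,X)$. Its hyperspecial subgroup determined by $G_{(p)}^\ad$ maps into $K_{1,p}$ and $K_p$. At small level we get surjections $Y_2\to Y_1$ and $Y_2\to Y$ over $\Q^p$. The second is the composite of the first with $Y_1\to Y$, so this last map is also defined over $\Q^p$.

The group $\Gamma$ acts by conjugation on $(G_1,X_1)$, preserving $X^+$ and $K_{1,p}$. Since $K^{p,\ad}$ is compact, we can choose $K_1^p$ to be stable under $\Gamma$. By functoriality of canonical models, $\Gamma$ acts on $\widetilde{Y}_1\to Y_1$ over $\Q^p$, through $[h,g]\mapsto[\gamma h,\gamma(g)]$. By Lemma~\ref{lem:formal}, the action extends to $\widetilde{\cY}_1\to\cY_1$. On $\cY_1$ it factors through the finite group $\Delta=\Gamma/\Gamma_1$. As $\Gamma$ is torsion free, $Y_1\to Y$ is a $\Delta$-torsor.

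\begin{proposition}\label{prop:free}
The group $\Delta$ acts freely on $\cY_1$.
\end{proposition}
\begin{proof}
For $\gamma\in\Gamma$, consider the $\Q$-vector space
\[
\cB_\gamma=\{b\in\End(H):\ bg=\gamma(g)b\text{ for all }g\in G_1\}.
\]
For $b\in\cB_\gamma$, the self-map $(h,e)\mapsto(\gamma h,be)$ of $X^+\times H$ descends to a morphism of variations of Hodge structure over $\Gamma_1\backslash X^+$. It thus gives an element
\[
[\gamma,b]\in\Hom(A,\gamma^*A)\otimes\Q.
\]
This is defined over $\Qbar$. By normality~\cite[I.2.7]{FC90}, it extends over the base change of $\cY_1$ to the integral closure of $\Z_{(p)}$ in $\Qbar$. The following properties are clear over $\CC$, and so hold everywhere:
\begin{itemize}
\item $[\gamma,b]$ is linear in $b$, and $\gamma^*[\gamma',b']\circ[\gamma,b]=[\gamma'\gamma,b'b]$;
\item $[\gamma_1,\gamma_1]$ is the identity of $A$, for $\gamma_1\in\Gamma_1$;
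\item in terms of the level structures at points $\tilde{y}$ and $\gamma\tilde{y}$ of $\widetilde{\cY}_1$, the map on Tate modules induced by $[\gamma,b]$ is the endomorphism $b$ of $H\otimes\A_f^p$.
\end{itemize}

Suppose that $\gamma$ fixes a point $y\in\cY_1(k)$. Lift $y$ to $\tilde{y}\in\widetilde{\cY}_1(k)$, and write $\gamma\tilde{y}=\tilde{y}a$ with $a\in\widehat{\Gamma}_1$. Lift $\gamma$ to $\tilde{\gamma}\in G_1^\der(\Qbar)$. Then $\tilde{\gamma}\in\cB_\gamma\otimes\Qbar$, and we get an element
\[
f=[\gamma,\tilde{\gamma}]_y\in\End(A_y)\otimes\Qbar,
\]
which acts on $H\otimes\A_f^p\otimes\Qbar$ as $a\tilde{\gamma}$. Both $\Delta$ and the center $Z$ of $G_1^\der$ are finite. So some power of $\tilde{\gamma}$ lies in $\Gamma_1$, and $f$ has finite order.

For each $\ell\neq p$, fix an embedding $\Qbar\subset\Qbar_\ell$. The algebra $\End(A_y)\otimes\Qbar$ acts faithfully on $H\otimes\Qbar_\ell$. Hence $(a_\ell\tilde{\gamma})^j$ is central if and only if $f^j=[1,z]_y$ for some $z\in Z(\Qbar)$, and this condition does not involve $\ell$. The image of $a\tilde{\gamma}$ in $G^\ad(\A_f^p)$ thus has the same finite order at every $\ell$. It lies in the neat group $K^{p,\ad}$, so this order is $1$.

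After changing the lift $\tilde{\gamma}$, we therefore have $f=1$, and $\tilde{\gamma}=a^{-1}$. Since $\Qbar\cap\A_f^p=\Q$ inside $\A_f^p\otimes\Qbar$, the element $\tilde{\gamma}$ is rational, and it lies in $K_1^p$. It lies in $K_{1,p}$ because $G^\der_{1,(p)}\to G_{(p)}^\ad$ is finite and $\gamma$ is integral at $p$. So $\gamma\in\Gamma_1$.
\end{proof}

\begin{proposition}\label{prop:quotient}
The quotient $\cY=\cY_1/\Delta$ is a good model for $\widetilde{Y}\to Y$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:free}, $\cY$ is smooth and quasi-projective, and $\widetilde{\cY}_1\to\cY$ is pro-finite \'etale. The generic fiber of this cover dominates $\widetilde{Y}$, which gives~\ref{good:cover}.

For~\ref{good:extend} we argue as in~\cite[3.21]{Moo98}. Let $O$ be a test ring, and let $y\in Y(O[1/p])$ lift to $\widetilde{Y}$. Choose $y_1\in Y_1(\Phi)$ above $y$, where $\Phi$ is a finite extension of $\on{Frac}O$. The map $\widehat{\Gamma}_1\to G^\ad(\A_f^p)$ factors through the Galois group of $\widetilde{Y}\to Y$. So the monodromy of $\widetilde{Y}_1$ at $y_1$ is central, and the absolute Galois group of $\Phi$ acts on $T_\ell(A_{y_1})$ through the finite group $Z(\Q_\ell)$, for a fixed $\ell\neq p$. Enlarge $\Phi$ to make this action trivial.

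Then $A_{y_1}$ has good reduction over a discrete valuation ring $O'$ of $\Phi$ dominating the localization $O_{(p)}$. As in the proof of Proposition~\ref{prop:hodge}, it follows that $y_1\in\cY_1(O')$. Since $O'\cap\on{Frac}O=O_{(p)}$, we get $y\in\cY(O_{(p)})$. So $y$ extends to a map $U\to\cY$, where $U\subset\Spec O$ is open with complement of codimension at least $2$. By Zariski--Nagata purity, $U$ is simply connected, and the map lifts to $\widetilde{\cY}_1$. As $\cY_1$ is a good model, we obtain a point of $\cY_1(O)$, whose image in $\cY(O)$ extends $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{subsec:components} and Proposition~\ref{prop:quotient}, the cover $\Sh_{K_p}\to\Sh_K$ has a good model $\cS_K$ over $\co_{E,(p)}$ for every neat $K^p$. The normalization of $\cS_K$ at a smaller level is finite \'etale over it, and is again a good model. By uniqueness, the transition maps are finite \'etale, so $\cS_{K_p}$ is regular and formally smooth. The action of $G(\A_f^p)$ extends by~\ref{formal:functorial}, and the extension property is~\ref{formal:extension}. It remains only to localize at $v$.
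\end{proof}

\begin{remark}\label{rem:all hodge}
Lemma~\ref{lem:dimension}, and hence Proposition~\ref{prop:hodge}, holds for every datum of Hodge type. So the canonical model is always the normalization described in~\eqref{subsec:hodge}.

To see this, let $x\in\cS^-(\co_L)$, and take a $G$-basis of $M(A_x/\Sig)$. The integer $\delta(x)$ can be read off from the module $\Sig\otimes\Lie G^\ad_{(p)}$ with Frobenius $\on{Ad}(F)$. By Fontaine's equivalence, and Lemma~\ref{lem:no poles} applied to modules of homomorphisms, this module is determined by the adjoint $p$-adic Galois representation at $x$. After a prime-to-$p$ Hecke translation and an extension of $L$, the point $x$ is the image of some $x_1\in Y_1(L)$. The two points have the same adjoint representations, since these are pulled back from the Shimura variety of $G^\ad$. As in the proof of Proposition~\ref{prop:quotient}, $A_{x_1}$ has good reduction after a further extension. Applying Lemma~\ref{lem:dimension} to each factor of $x_1$ and adding the results gives $\delta(x)=\dim X$.
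\end{remark}

\end{document}
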